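\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Atheorem}{Theorem}
\renewcommand{\theAtheorem}{\Alph{Atheorem}}
\newtheorem{Acorollary}[Atheorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\IA}{\operatorname{IA}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\FP}{\operatorname{FP}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ov}[1]{\overline{#1}}

\title[Automorphism groups of free soluble groups]
{Finiteness properties of automorphism groups of free soluble groups}
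\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S_{n,d}$ be the free soluble group of rank $n$ and derived length $d$.
We prove that $\Aut(S_{n,d})$ is not finitely generated when $n\ge 3$ and
$d\ge 3$. This answers Mal'cev's finite generation question in all the
remaining cases. The proof uses a determinant-like invariant of Nielsen
equivalence, and it applies to many other relatively free groups.
We also prove that $\Aut(S_{n,2})$ is not of type $\FP_{n-2}$ for any $n\ge 3$.
In particular, the automorphism group of the free metabelian group of rank $4$
is not finitely presented.
\end{abstract}

\maketitle

\section{Introduction}\label{SecIntro}

\subsection{Nielsen equivalence related to automorphisms of relatively free groups}
Let $F$ be the free group on $x_1,\dots,x_n$ and let $G=F/V$, where $V$ is a fully
invariant subgroup. An automorphism $\phi$ of $G$ is determined by the generating
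vector $(\phi(x_1),\dots,\phi(x_n))$. It is called \emph{tame} if it is induced by
an automorphism of $F$. Two automorphisms lie in the same left coset of the tame
subgroup exactly when their vectors are Nielsen equivalent. Invariants of Nielsen
equivalence therefore measure how much larger $\Aut(G)$ is than its tame subgroup,
which is finitely generated by Nielsen's theorem.

Our main examples are the free soluble groups $S_{n,d}=F/F^{(d)}$, and among them the
free metabelian groups $M_n=S_{n,2}$. The following two questions appear in the
problem list of Baumslag, Myasnikov and Shpilrain \cite{BMS02}. We use the numbering
of its online version.
\begin{itemize}
\item[(S1)] (Mal'cev) Is $\Aut(S_{n,d})$ finitely generated?
\item[(M2)] Is $\Aut(M_n)$ finitely presented for $n>3$?
\end{itemize}

In rank two, all automorphisms of $S_{2,d}$ are tame \cite{Bac65,BFM76}.
Bachmuth and Mochizuki proved that $\Aut(M_3)$ is not finitely generated \cite{BM82},
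and that all automorphisms of $M_n$ are tame for $n\ge4$ \cite{BM85}. The latter
result is also due to Roman'kov. For $n\ge3$ and $d\ge3$, Gupta and Levin \cite{GL91}
and Shpilrain \cite{Shp91} found automorphisms of $S_{n,d}$ which are not tame.
Shpilrain \cite{Shp97} later found some which do not lift to $S_{n,d+1}$. These
results show that the Nielsen automorphisms do not generate, but they do not exclude
other finite generating sets. To our knowledge, (S1) was undecided for every pair
$n,d\ge3$, and (M2) for every $n\ge4$.

Our approach to (S1) resembles one which Guyot \cite{Guy16} uses to classify the generating vectors
of Abelian-by-cyclic groups. One passes to a quotient of a group ring on which a
suitable derivation is defined. Nielsen transformations then become matrix operations
on rows, and a determinant taken modulo the trivial units is an invariant.
The torsion of Lustig and Moriah \cite{LM93} is an earlier invariant of this kind.
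We use determinant-like maps to show that no finite set of automorphisms generates all the
others and, in the metabelian case, that no finite set of relations suffices in rank $4$.

\subsection{Main results}
We write $\gamma_cN$ for the $c$-th term of the lower central series of a group $N$,
so that $\gamma_2N=N'$.

\begin{Atheorem}[Section \ref{SecGen}]\label{ThGen}
Let $n\ge3$, let $c\ge2$, and let $N$ be a non-trivial fully invariant subgroup of $F$
contained in $F'$. Assume that at least one of the following holds:
\begin{itemize}
\item[$(i)$] $N\le F''$.
\item[$(ii)$] $c\ge3$.
\end{itemize}
Then $\Aut(F/\gamma_cN)$ is not finitely generated.
\end{Atheorem}

The proof has two steps. Put $G=F/\gamma_cN$ and $Q=F/F'$. We first show that the Fox
Jacobian of an automorphism of $G$ is well defined over a $Q$-graded ring $B$, which is
a square-zero extension of $\Z[F/N]$. We then replace the determinant by a logarithmic
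derivative. This gives a crossed homomorphism $\Delta$ from $\Aut(G)$ to a $Q$-graded
module. On a finitely generated subgroup, only finitely many $\GL_n(\Z)$-orbits of
degrees can occur in the values of $\Delta$. We exhibit automorphisms for which
infinitely many occur.

Testing tameness by a trace of the Jacobian goes back to Bryant, Gupta, Levin and
Mochizuki \cite{BGLM90}, and non-commutative determinants are used for this purpose in
\cite{Shp97}. The logarithmic derivative is a form of the Dennis trace
\cite[Section 8.4]{Lod92}. Our contribution is the ring $B$ and the use of its grading.

Recall that a group $H$ is \emph{of type $\FP_k$} if $\Z$ has a free
$\Z[H]$-resolution which is finitely generated in degrees at most $k$. Finitely
generated groups are of type $\FP_1$, and finitely presented groups are of type $\FP_2$
\cite[Section VIII.4]{Bro82}. Let $\IA(M_n)$ be the group of automorphisms of $M_n$
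which act trivially on $Q$.

\begin{Atheorem}[Section \ref{SecMet}]\label{ThMet}
Let $n\ge3$. No group $H$ with $\IA(M_n)\le H\le\Aut(M_n)$ is of type $\FP_{n-2}$.
\end{Atheorem}

The case $n=3$ recovers the theorem of \cite{BM82}. The automorphisms used in the proof
are relatives of Cohn's non-elementary matrix \cite{Coh66}. The strategy is to defeat a
finiteness property by unipotent elements with poles. Bux, Mohammadi and Wortman
\cite{BMW10} do this for $\SL_n(\Z[t])$ by means of a building. We use instead a cocycle
given by a normalized determinant of unimodular rows.

\subsection{Applications}
Together with the results recalled above, Theorem \ref{ThGen} answers (S1) completely.

\begin{Acorollary}\label{CorSol}
Let $n,d\ge1$. The group $\Aut(S_{n,d})$ is finitely generated if, and only if, one of
the following holds:
\begin{itemize}
\item[$(i)$] $n\le2$.
\item[$(ii)$] $d=1$.
\item[$(iii)$] $d=2$ and $n\ge4$.
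\end{itemize}
\end{Acorollary}

The same theorem covers the free polynilpotent groups of rank at least $3$ which are not
Abelian-by-nilpotent.

\begin{Acorollary}\label{CorPoly}
Let $n\ge3$ and let $V=\gamma_{c_l}(\cdots\gamma_{c_2}(\gamma_{c_1}F)\cdots)$, with all
$c_i\ge2$. If $l\ge3$, or if $l=2$ and $c_2\ge3$, then $\Aut(F/V)$ is not finitely
generated.
\end{Acorollary}

The invariant $\Delta$ also separates an explicit family of bases.

\begin{Acorollary}\label{CorNielsen}
Let $n,d\ge3$. There is a word $r\in F^{(d-1)}$ in the letters $x_2,x_3$ such that
\[
(x_1^{k+1}\,r\,x_1^{-k},\,x_2,\dots,x_n),\qquad k\ge0,
\]
are pairwise Nielsen inequivalent bases of $S_{n,d}$.
\end{Acorollary}

Finally, Theorem \ref{ThMet} gives a negative answer to (M2) in rank $4$.

\begin{Acorollary}\label{CorM4}
The group $\Aut(M_4)$ is not finitely presented. For $n=4$, the kernel of
$\Aut(F)\to\Aut(M_4)$ is not the normal closure of a finite set.
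\end{Acorollary}

We do not decide whether $\Aut(M_n)$ is finitely presented for $n\ge5$. In these ranks,
Theorem \ref{ThMet} only rules out higher finiteness properties.

Section \ref{SecPrelim} fixes the notation and collects three auxiliary lemmas.
Theorems \ref{ThGen} and \ref{ThMet} are proved in Sections \ref{SecGen} and
\ref{SecMet}, which are independent of each other. The corollaries are deduced in
Section \ref{SecCor}.

\section{Preliminary results}\label{SecPrelim}

\subsection{Notation and definitions}
We set $[g,h]=ghg^{-1}h^{-1}$ and compose maps from right to left. The group $Q=F/F'$ is
written multiplicatively, and $R=\Z[Q]=\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$. The units of
$R$ are the elements of $\pm Q$. A bar denotes the image in $Q$ or in $R$.

Let $\partial_1,\dots,\partial_n\colon F\to\Z[F]$ be the Fox derivatives, and let
$\partial g$ be the row $(\partial_1g,\dots,\partial_ng)$. Thus $\partial x_i$ is the
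$i$-th standard basis vector and $\partial(gh)=\partial g+g\,\partial h$. In any quotient
ring of $\Z[F]$, we have
\begin{align}
\partial[g,h]&=(g-1)\partial h-(h-1)\partial g
  &&\text{if $g$ and $h$ commute in this ring,}\label{EqComm}\\
\partial(ghg^{-1})&=g\,\partial h
  &&\text{if $h=1$ in this ring.}\label{EqConj}
\end{align}
We use the following classical theorem of Magnus \cite{Mag39}.

\begin{theorem}\label{ThMagnus}
An element $g\in F$ lies in $F''$ if and only if $\ov{\partial g}=0$. Consequently
$g\mapsto\ov{\partial g}$ induces an injective map $M_n\to R^n$.
\end{theorem}

We also use the basic facts on the lower central series of a free group $L$ of finite
rank \cite[Chapter 5]{MKS66}. The quotients $\gamma_jL/\gamma_{j+1}L$ are free Abelian and
form the free Lie ring, and $\bigcap_j\gamma_jL=1$. An element lies in $\gamma_jL$ if and
only if its expansion under $x_i\mapsto1+X_i$ has no term of degree $1,\dots,j-1$.

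\subsection{Jacobian matrices}
Let $G=F/V$ with $V$ fully invariant. A ring $A=\Z[F]/\mathfrak a$ is \emph{admissible}
for $G$ if
\begin{itemize}
\item every endomorphism of $F$ maps $\mathfrak a$ into itself, and
\item $w=1$ and $\partial w=0$ hold over $A$ for every $w\in V$.
\end{itemize}
In this case, $\partial$ induces a map $G\to A^n$. Moreover, every endomorphism $\phi$ of
$G$ induces a ring endomorphism of $A$, again denoted by $\phi$. The \emph{Jacobian}
$J_\phi$ is the square matrix over $A$ whose $i$-th row is $\partial\phi(x_i)$. By Theorem
\ref{ThMagnus}, the ring $R$ is admissible for $M_n$.

\begin{lemma}\label{LemChain}
Let $A$ be admissible for $G$. For endomorphisms $\phi,\psi$ of $G$ and $g\in G$, we have
\[
\partial\phi(g)=\phi(\partial g)J_\phi,\qquad J_{\phi\psi}=\phi(J_\psi)J_\phi .
\]
If $\phi$ is an automorphism, then $J_\phi\in\GL_n(A)$.
\end{lemma}

\begin{proof}
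As functions $\delta$ of $g$, both sides of the first identity satisfy
$\delta(gh)=\delta(g)+\phi(g)\delta(h)$, and they agree on the $x_i$. Hence they are equal.
Taking $g=\psi(x_i)$ gives the second identity. Applied to $\phi\phi^{-1}$ and to
$\phi^{-1}\phi$, it shows that $\phi(J_{\phi^{-1}})$ is a two-sided inverse of $J_\phi$.
\end{proof}

\subsection{Lifting automorphisms}
The next lemma is standard.

\begin{lemma}\label{LemLift}
Let $N$ be a fully invariant subgroup of $F$ and let $c\ge2$. An endomorphism $\phi$ of
$G=F/\gamma_cN$ which induces an automorphism of $F/N'$ is an automorphism.
\end{lemma}

\begin{proof}
Let $N_0=N/\gamma_cN$ and $H=\phi(G)$. We have $HN_0'=G$, so that $(H\cap N_0)N_0'=N_0$.
Since $N_0$ is nilpotent, this forces $N_0\le H$, and hence $\phi$ is onto. As $G$ is
relatively free, there is an endomorphism $\psi$ with $\phi\psi=1$. It also induces an
automorphism of $F/N'$, so it is onto as well. Thus $\psi$ is bijective and
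$\phi=\psi^{-1}$.
\end{proof}

\subsection{Laurent polynomials with few terms}
This subsection is needed only for Theorem \ref{ThMet}. We rely on the finiteness theorem
for unit equations, due to Evertse and to van der Poorten and Schlickewei; see
\cite[Theorem 1.1]{ESS02}.

\begin{theorem}\label{ThUnit}
Let $\Lambda\le\Q^\times$ be finitely generated and let $c_1,\dots,c_k\in\Q^\times$. The
equation $c_1\xi_1+\dots+c_k\xi_k=1$ has only finitely many solutions in $\Lambda^k$ for
which no non-empty subsum of the left-hand side vanishes.
\end{theorem}

\begin{lemma}\label{LemSparse}
Let $m,b\ge1$. There are positive integers $\lambda_1,\dots,\lambda_m$ such that
$f(\lambda_1,\dots,\lambda_m)\neq0$ for every non-zero
$f\in\Z[x_1^{\pm1},\dots,x_m^{\pm1}]$ which has at most $b$ terms and whose coefficients
have absolute value at most $b$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be generated by distinct primes $p_1,\dots,p_m$. Consider the relations
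$c_0\xi_0+\dots+c_k\xi_k=0$ with $1\le k<b$, $c_i\in\Z$, $0<|c_i|\le b$ and
$\xi_i\in\Lambda$, in which no proper non-empty subsum vanishes. Dividing by $-c_0\xi_0$
and applying Theorem \ref{ThUnit}, we see that the ratios $\xi_1/\xi_0$ form a finite set
$\Xi$. Choose $e\ge1$ such that no element of $\Xi\setminus\{1\}$ is an $e$-th power in
$\Lambda$, and set $\lambda_i=p_i^{\,e}$.

Suppose that $f(\lambda_1,\dots,\lambda_m)=0$. A minimal vanishing subsum is a relation as
above, in which the $\xi_i$ are pairwise distinct $e$-th powers. This contradicts the
choice of $e$.
\end{proof}

\section{Generators of $\Aut(F/\gamma_cN)$}\label{SecGen}

This section contains the proof of Theorem \ref{ThGen}. We keep its hypotheses and set
$G=F/\gamma_cN$.

\subsection{An admissible ring}
Let $E=F/[N,F]$ and $Z=N/[N,F]$. The subgroup $Z$ is central in $E$ and lies in $E'$. Let
$\mathfrak b\subset\Z[E]$ be the additive span of the elements
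\begin{equation}\label{EqIdeal}
(z-1)(g-1)h,\qquad z\in Z,\ g\in E',\ h\in E .
\end{equation}
This is a two-sided ideal, and we set $B=\Z[E]/\mathfrak b$.

The ideal $\mathfrak b$ is homogeneous for the grading of $\Z[E]$ by $Q$. Hence
$B=\bigoplus_{q\in Q}B_q$, where $B_q$ is spanned by the elements $h\in E$ with
$\ov h=q$. The map $\Z[E]\to R$ factors through $B$, and its kernel is spanned by the
elements $(g-1)h$ with $g\in E'$ and $h\in E$. Therefore
\begin{equation}\label{EqKill}
(z-1)\beta=0\quad\text{for all $z\in Z$ and all $\beta\in B$ with $\ov\beta=0$.}
\end{equation}
In particular, $z-1$ is a central element of $B$ whose square is zero.

\begin{lemma}\label{LemAdm}
The ring $B$ is admissible for $G$.
\end{lemma}

\begin{proof}
Every endomorphism of $F$ preserves $N$, $[N,F]$ and $F'$, so the first condition holds.
The elements $w\in F$ with $w=1$ and $\partial w=0$ over $B$ form a subgroup $V_B$.
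Let $g,h\in N$. They commute in $B$, so that
\[
\partial[g,h]=(g-1)\partial h-(h-1)\partial g
\]
by \eqref{EqComm}.

If $N\le F''$, then $\ov{\partial g}=\ov{\partial h}=0$ by Theorem \ref{ThMagnus}, and both
terms vanish by \eqref{EqKill}. Thus $N'\le V_B$ in case $(i)$.

For any $N$, suppose that $g\in N'$. Then $g=1$ in $B$, so the first term vanishes. Since
$N'\le F''$, we have $\ov{\partial g}=0$, and the second term vanishes too. Thus
$\gamma_3N\le V_B$, which settles case $(ii)$.
\end{proof}

All Jacobians in this section are taken over $B$.

\subsection{The invariant $\Delta$}
Let $[B,B]$ be the additive span of the elements $\alpha\beta-\beta\alpha$. It is a graded
subgroup of $B$, so that
\[
W=(B/[B,B])\otimes_\Z Q
\]
decomposes as $W=\bigoplus_{q\in Q}W_q$, where $W_q$ is the image of $B_q\otimes Q$. The
group $\Aut(G)$ acts diagonally on $W$, and $\phi W_q=W_{\phi(q)}$.

View $B\otimes_\Z Q$ as a $B$-bimodule through its first factor. Define the additive map
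$\theta\colon B\to B\otimes_\Z Q$ by $\theta(\beta)=\beta\otimes q$ for $\beta\in B_q$. It
satisfies $\theta(\alpha\beta)=\theta(\alpha)\beta+\alpha\theta(\beta)$ and commutes with
$\Aut(G)$. We apply $\theta$ to matrices entrywise and set
\[
\dlog J=\tr\bigl(J^{-1}\theta(J)\bigr)\in W,\qquad J\in\GL_n(B).
\]
Since the trace is invariant under cyclic permutations modulo $[B,B]$, we have
\[
\dlog(JK)=\tr\bigl(K^{-1}J^{-1}\theta(J)K\bigr)+\tr\bigl(K^{-1}\theta(K)\bigr)
=\dlog J+\dlog K .
\]
If $J$ is upper or lower triangular with invertible diagonal entries $u_i$, then
$\dlog J$ is the class of $\sum_iu_i^{-1}\theta(u_i)$.

For $\phi\in\Aut(G)$, we define
\[
\Delta(\phi)=\dlog J_\phi .
\]
Lemma \ref{LemChain} yields
\begin{equation}\label{EqCrossed}
\Delta(\phi\psi)=\Delta(\phi)+\phi\Delta(\psi).
\end{equation}

For $q\in Q\simeq\Z^n$, let $|q|\ge0$ be the greatest common divisor of the coordinates of
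$q$. This number is invariant under $\Aut(Q)$. For $k\ge0$, set
\[
W(k)=\bigoplus_{|q|\le k}W_q,\qquad
\Gamma_k=\{\phi\in\Aut(G)\;;\;\Delta(\phi)\in W(k)\}.
\]

\begin{proposition}\label{PropChain}
The sets $\Gamma_0\subset\Gamma_1\subset\cdots$ are subgroups of $\Aut(G)$, and their union
is $\Aut(G)$. Every tame automorphism lies in $\Gamma_0$.
\end{proposition}

\begin{proof}
The subgroups $W(k)$ are $\Aut(G)$-invariant and exhaust $W$, so the first assertion
follows from \eqref{EqCrossed}. The tame subgroup is generated by the Nielsen automorphisms
$x_i\mapsto x_jx_i$ and $x_i\mapsto x_i^{-1}$. Their Jacobians are triangular, with diagonal
entries of the form $u=\pm h$ for some $h\in E$. For such an entry,
$u^{-1}\theta(u)=1\otimes\ov h$ lies in $W(0)$.
\end{proof}

It remains to show that every $\Gamma_k$ is a proper subgroup.

\subsection{Traces on $B$}\label{SecTraces}
Let $L=\langle x_2,x_3\rangle\le F$. Since $L$ contains a copy of $F$ and $N$ is fully
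invariant, we have $N\cap L\neq1$. Let $\nu\ge2$ be the largest integer such that
$N\cap L\le\gamma_\nu L$. Choose $r\in N\cap L$ outside $\gamma_{\nu+1}L$, and a
homomorphism $\chi_0\colon\gamma_\nu L\to\Z$ which kills $\gamma_{\nu+1}L$ but not $r$.

For $s\in\Z$, let $\rho_s\colon F\to L$ be the homomorphism which sends $x_1$ to $x_2^s$,
fixes $x_2$ and $x_3$, and kills the other generators. Then $\rho_s(N)\le N\cap L$, so we
may define
\[
\chi=\chi_0\circ\rho_0\colon N\to\Z .
\]
This homomorphism kills $[N,F]$, so we also regard it as defined on $Z$. It satisfies
$\chi(r)\neq0$.

\begin{lemma}\label{LemCentralizer}
Let $g\in x_1^kF'$ with $k\neq0$. If $h\in F$ satisfies $[h,g]\in N$, then
$\chi([h,g])=0$.
\end{lemma}

\begin{proof}
We have $\rho_0(g)\in\gamma_2L$. If $\nu=2$, then
$\rho_0([h,g])\in\gamma_3L=\gamma_{\nu+1}L$ and we are done.

Assume that $\nu\ge3$. Then $N\le\gamma_3F$. Indeed, if $w\in N$ had a non-zero coordinate
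on $[x_i,x_j]$ in $\gamma_2F/\gamma_3F$, then sending $x_i,x_j$ to $x_2,x_3$ and killing the
other generators would map $w$ to an element of $N\cap L$ outside $\gamma_3L$.

The elements $h$ with $[h,g]\in N$ form a subgroup which contains $g$. On this subgroup,
$h\mapsto\chi([h,g])$ is a homomorphism, because
$[h_1h_2,g]=h_1[h_2,g]h_1^{-1}[h_1,g]$. As $[h,g]\in\gamma_3F$, we have
$\ov h\wedge\ov g=0$ in $\Lambda^2Q$, so that $\ov h=x_1^a$ for some $a\in\Z$. Replacing $h$
by $h^kg^{-a}$ multiplies $\chi([h,g])$ by $k$. Hence we may assume that $h\in F'$.

Let $s\neq0$, and suppose that $\rho_s(h)\in\gamma_jL\setminus\gamma_{j+1}L$. Then $j\ge2$.
We have $\rho_s(g)\in x_2^{ks}L'$. In a free Lie ring, no non-zero homogeneous element of
degree at least $2$ commutes with a generator. Therefore
$[\rho_s(h),\rho_s(g)]\notin\gamma_{j+2}L$. This commutator lies in
$N\cap L\le\gamma_\nu L$, so $j\ge\nu-1$. Thus $\rho_s(h)\in\gamma_{\nu-1}L$ for every
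$s\neq0$.

Each coefficient of the expansion of $\rho_s(h)$ under $x_i\mapsto1+X_i$ is a polynomial
function of $s$. Those of degrees $1,\dots,\nu-2$ vanish for all $s\neq0$, hence also for
$s=0$. So $\rho_0(h)\in\gamma_{\nu-1}L$, and
$\rho_0([h,g])\in[\gamma_{\nu-1}L,\gamma_2L]\le\gamma_{\nu+1}L$.
\end{proof}

For $\beta\in B$, let $\beta[k]\in\Z$ denote the coefficient of the monomial $x_1^k$ in
$\ov\beta\in R$.

\begin{proposition}\label{PropTrace}
For every $k\ge1$, there is an additive map $f_k\colon B\to\Z$ such that
\begin{itemize}
\item[$(i)$] $f_k$ vanishes on $[B,B]$ and on $B_q$ for every $q\neq x_1^k$.
\item[$(ii)$] $f_k((z-1)\beta)=\chi(z)\,\beta[k]$ for all $z\in Z$ and $\beta\in B$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $X=\{g\in E\;;\;\ov g=x_1^k\}$. The group $E\times Z$ acts on $X$ by
$(h,z)\cdot g=zhgh^{-1}$. If $(h,z)$ fixes $g$, then $[h,g]=z^{-1}$, so $\chi(z)=0$ by
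Lemma \ref{LemCentralizer}. Choose a point $g_0$ in each orbit. The formula
\[
f(zhg_0h^{-1})=\chi(z)
\]
then defines a function on $X$. We extend it by zero to $E$, and then linearly to $\Z[E]$.
By construction, $f$ is a class function on $E$, and $f(zg)-f(g)=\chi(z)$ for $g\in X$ and
$z\in Z$.

It follows that $f((z-1)\beta)$ is the product of $\chi(z)$ and the coefficient of $x_1^k$
in $\ov\beta$, for every $\beta\in\Z[E]$. In particular, $f$ kills the elements
\eqref{EqIdeal}. The induced map $f_k$ on $B$ satisfies $(i)$ and $(ii)$.
\end{proof}

\subsection{Automorphisms outside $\Gamma_{k-1}$}

\begin{lemma}\label{LemExamples}
For every $k\ge1$, there is $\phi_k\in\Aut(G)$ which fixes $x_2,\dots,x_n$ and satisfies
\[
\partial_1\phi_k(x_1)=1+(r-1)\beta
\]
for some $\beta\in B$ with $\beta[k]\neq0$.
\end{lemma}

\begin{proof}
Note that $\partial_1r=0$, since $r\in L$.

Assume first that $N\le F''$. Define an endomorphism $\phi_k$ fixing $x_2,\dots,x_n$ by
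\begin{equation}\label{EqPhi}
\phi_k(x_1)=x_1^{k+1}\,r\,x_1^{-k}=wx_1,\qquad\text{where } w=x_1^{k+1}\,r\,x_1^{-k-1}.
\end{equation}
In $F/N'$, the elements $w^{\pm1}x_1$ and $x_1$ act by conjugation in the same way on the
Abelian group $N/N'$. Hence the two endomorphisms $x_1\mapsto w^{\pm1}x_1$ of $F/N'$ both fix
$w$, and they are inverse to each other. By Lemma \ref{LemLift}, $\phi_k$ is an automorphism
of $G$. Since $r$ is central in $B$, we have
\begin{align*}
\partial_1\phi_k(x_1)&=(1+x_1+\dots+x_1^k)-r\,(x_1+\dots+x_1^k)\\
&=1-(r-1)(x_1+\dots+x_1^k).
\end{align*}
So we can take $\beta=-(x_1+\dots+x_1^k)$.

Assume now that $N\not\le F''$. By Theorem \ref{ThMagnus}, some $h\in N$ satisfies
$\ov{\partial h}\neq0$. As $N$ is invariant under permutations of the generators, we may
suppose that $\ov{\partial_1h}\neq0$. By \eqref{EqConj}, conjugating $h$ multiplies
$\ov{\partial_1h}$ by an arbitrary monomial. We may therefore suppose that
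$\beta=\partial_1h$ satisfies $\beta[k]\neq0$. Set $\phi_k(x_1)=[r,h]x_1$. This endomorphism
induces the identity on $F/N'$, so it is an automorphism by Lemma \ref{LemLift}. Since
$[r,h]=1$ in $B$, formula \eqref{EqComm} gives
$\partial_1\phi_k(x_1)=1+(r-1)\partial_1h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThGen}]
Let $k\ge1$, and let $\phi_k$ and $\beta$ be as in Lemma \ref{LemExamples}. The matrix
$J_{\phi_k}$ is upper triangular with diagonal $(1+(r-1)\beta,1,\dots,1)$. The element $r-1$
is central, belongs to the component of $B$ indexed by the identity of $Q$, and has square
zero. Hence $\Delta(\phi_k)$ is the class of
\begin{equation}\label{EqValue}
\bigl(1-(r-1)\beta\bigr)(r-1)\theta(\beta)=(r-1)\theta(\beta).
\end{equation}

By Proposition \ref{PropTrace}$(i)$, the map $f_k\otimes\mathrm{id}\colon W\to\Z\otimes Q$ is
well defined and vanishes on $W(k-1)$. By Proposition \ref{PropTrace}$(ii)$, it sends
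$\Delta(\phi_k)$ to $\chi(r)\beta[k]\otimes x_1^k$, which is not zero. Thus
$\phi_k\notin\Gamma_{k-1}$.

By Proposition \ref{PropChain}, the group $\Aut(G)$ is the union of an ascending chain of
proper subgroups. So it is not finitely generated.
\end{proof}

\section{Relations of $\Aut(M_n)$}\label{SecMet}

This section contains the proof of Theorem \ref{ThMet}. Fox derivatives and Jacobians are
now taken over $R$. We fix $n\ge3$ and write $m=n-1$ and $t=x_n$.

Let $\K=\Q(x_1,\dots,x_m)(t)$ be the fraction field of $R$. Let $v$ be its $t$-adic
valuation, which is trivial on $\Q(x_1,\dots,x_m)^\times$. We set $v(0)=\infty$.

\subsection{A determinant of linear forms}
Let $P=R^n$ with standard basis $e_1,\dots,e_n$, and let $P^*=\Hom_R(P,R)$ with dual basis
$e_1^*,\dots,e_n^*$. By Lemma \ref{LemChain}, the group $\Aut(M_n)$ acts semilinearly on $P$
by $\phi\cdot p=\phi(p)J_\phi$, and $\phi\cdot\partial g=\partial\phi(g)$. It acts on $P^*$ by
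\[
(\phi\ell)(\phi\cdot p)=\phi(\ell(p)).
\]
The form $\sigma=\sum_i(x_i-1)e_i^*$ satisfies $\sigma(\partial g)=\ov g-1$, so it is fixed by
$\Aut(M_n)$.

For $\ell_1,\dots,\ell_m\in P^*\otimes_R\K$, we set
\[
D(\ell_1,\dots,\ell_m)=\det(\ell_1,\dots,\ell_m,\sigma),
\]
where the determinant is taken in the basis $(e_i^*)$. For instance,
$D(e_1^*,\dots,e_m^*)=t-1$. Evaluating the forms on the basis $(\phi\cdot e_i)$ gives
\begin{equation}\label{EqDet}
D(\phi\ell_1,\dots,\phi\ell_m)=(\det J_\phi)^{-1}\,\phi\bigl(D(\ell_1,\dots,\ell_m)\bigr),
\qquad\det J_\phi\in\pm Q .
\end{equation}
Thus, for $\ell_j\in P^*$, the Laurent polynomials $D(\phi\ell_1,\dots,\phi\ell_m)$ and
$D(\ell_1,\dots,\ell_m)$ have the same number of terms, and the same coefficients up to sign.

Let $\lambda_1,\dots,\lambda_m$ be positive integers, to be chosen later. For $1\le i\le m$,
we set
\[
a_i=x_i-\lambda_i,\qquad \kappa_i=\partial[t,x_i]=(t-1)e_i-(x_i-1)e_n,
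\]
and we define
\[
u=a_1\kappa_1+\dots+a_m\kappa_m\in P .
\]
Note that $\sigma(\kappa_i)=0$, and hence $\sigma(u)=0$. Let $\ev\colon R\to\Q[t^{\pm1}]$ be the
ring homomorphism which sends $x_i$ to $\lambda_i$ for $i\le m$ and fixes $t$.

\begin{lemma}\label{LemIneq}
For all $\ell_1,\dots,\ell_m\in P^*$, we have
\[
v\bigl(\ev D(\ell_1,\dots,\ell_m)\bigr)\ \ge\ v(\ell_1(u))+\dots+v(\ell_m(u)).
\]
\end{lemma}

\begin{proof}
Let $\ell\in P^*$ and $i\le m$. Take the ordinary partial derivative of
$\ell(u)=\sum_ja_j\ell(\kappa_j)$ with respect to $x_i$, and then apply $\ev$. Since
$\ev a_j=0$ for all $j$, the result is $\ev\ell(\kappa_i)$. Neither operation decreases $v$ on
$R$. Hence
\[
v(\ev\ell(\kappa_i))\ge v(\ell(u)).
\]
Evaluating $\ell_1,\dots,\ell_m,\sigma$ on $\kappa_1,\dots,\kappa_m,e_n$ gives
\[
\det\bigl(\ell_j(\kappa_i)\bigr)_{1\le i,j\le m}=(t-1)^{m-1}D(\ell_1,\dots,\ell_m).
\]
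We apply $\ev$, expand the determinant on the left, and use $v(t-1)=0$.
\end{proof}

\subsection{Transvections}
Let $\mu\in P^*$ with $\mu(u)=0$. By \eqref{EqConj}, the set $\partial(M_n')$ is a submodule of
$P$. It contains the $\kappa_i$, so there are $w_i\in M_n'$ with $\partial w_i=\mu(e_i)u$. Let
$T_\mu$ be the endomorphism $x_i\mapsto w_ix_i$ of $M_n$. It is the identity on $Q$, and its
Jacobian is the matrix of the transvection
\[
p\mapsto p+\mu(p)u .
\]
By Theorem \ref{ThMagnus}, an endomorphism of $M_n$ is determined by its Jacobian. Hence
$T_0=1$ and $T_\mu T_{\mu'}=T_{\mu+\mu'}$. So the $T_\mu$ form an Abelian subgroup $U$ of
$\IA(M_n)$.

For $\ell\in P^*$, we have $T_\mu\ell=\ell-\ell(u)\mu$. In particular, $U$ preserves $\ell(u)$.
It preserves $D$ by \eqref{EqDet}, since the above transvection has determinant $1+\mu(u)=1$.

\subsection{A cocycle with bounded poles}
Let $\IA(M_n)\le H\le\Aut(M_n)$. Let $(C_\bullet,\delta)$ be the standard resolution of $\Z$ over
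$\Z[H]$. Thus $C_k$ is the free Abelian group on $H^{k+1}$, the group $H$ acts diagonally, and
$\delta$ is the alternating sum of the omissions of one entry.

\begin{proposition}\label{PropCocycle}
Let $\Sigma$ be a finite subset of $H$. For a suitable choice of $\lambda_1,\dots,\lambda_m$,
there is an additive map $\omega\colon C_{m-1}\to\K$ such that the following hold:
\begin{itemize}
\item[$(i)$] $\omega$ is $U$-invariant and $\omega\circ\delta=0$.
\item[$(ii)$] $v(\omega(\phi s_1,\dots,\phi s_m))\ge0$ for all $\phi\in H$ and
$s_1,\dots,s_m\in\Sigma$.
\item[$(iii)$] There is $\zeta\in C_{m-1}$ whose image in the complex of coinvariants
$(C_\bullet)_U$ is a cycle, and such that $v(\omega(\zeta))=-1$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\ell=e_1^*$. Consider the finitely many Laurent polynomials
\[
D(e_1^*,\dots,e_m^*)\quad\text{and}\quad D(s_1\ell,\dots,s_m\ell),\qquad s_j\in\Sigma .
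\]
Let $b$ bound their numbers of terms and the absolute values of their coefficients. Choose the
$\lambda_i$ as in Lemma \ref{LemSparse}.

Let $f\in R$ be non-zero and satisfy the same two bounds. The coefficient of the lowest power of
$t$ in $f$ is a Laurent polynomial in $x_1,\dots,x_m$ to which Lemma \ref{LemSparse} applies.
Hence $v(\ev f)=v(f)$. By \eqref{EqDet} and Lemma \ref{LemIneq}, we conclude that
\begin{equation}\label{EqGood}
v\bigl(D(\ell_1,\dots,\ell_m)\bigr)\ \ge\ v(\ell_1(u))+\dots+v(\ell_m(u))
\end{equation}
whenever $(\ell_1,\dots,\ell_m)$ is of the form $(\phi e_1^*,\dots,\phi e_m^*)$ or
$(\phi s_1\ell,\dots,\phi s_m\ell)$, with $\phi\in H$ and $s_j\in\Sigma$.

For tuples of the first form, the left-hand side of \eqref{EqGood} is finite. Hence
$(\phi\ell)(u)\neq0$ for every $\phi\in H$. We may therefore define
\[
\ell_\phi=\frac{\phi\ell}{(\phi\ell)(u)},\qquad
\omega(\phi_1,\dots,\phi_m)=D(\ell_{\phi_1},\dots,\ell_{\phi_m}).
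\]
Assertion $(ii)$ is the inequality \eqref{EqGood} for tuples of the second form.

$(i)$. The map $\omega$ is $U$-invariant, because $U$ preserves $D$ and the values of linear forms
at $u$. Let $\phi_0,\dots,\phi_m\in H$. Cramer's rule for the $n+1$ vectors
$\ell_{\phi_0},\dots,\ell_{\phi_m},\sigma$ in an $n$-dimensional space gives
\[
\sum_{j=0}^m(-1)^j\,\omega(\phi_0,\dots,\widehat{\phi_j},\dots,\phi_m)\,\ell_{\phi_j}\in\K\sigma .
\]
We evaluate at $u$. Since $\ell_{\phi_j}(u)=1$ and $\sigma(u)=0$, we obtain
$\omega(\delta(\phi_0,\dots,\phi_m))=0$.

$(iii)$. We have $e_j^*(u)=(t-1)a_j$ for $j\le m$. So the forms
\[
\mu_1=t^{-1}(a_me_1^*-a_1e_m^*),\qquad \mu_j=a_me_j^*-a_je_m^*\quad(2\le j\le m-1)
\]
vanish at $u$. Put $g_j=T_{\mu_j}$ and
\[
\zeta=\sum_\pi\sgn(\pi)\,
\bigl(1,\ g_{\pi(1)},\ g_{\pi(1)}g_{\pi(2)},\ \dots,\ g_{\pi(1)}\cdots g_{\pi(m-1)}\bigr),
\]
where $\pi$ ranges over the permutations of $\{1,\dots,m-1\}$. This is the Pontryagin product of
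commuting elements of $U$, so its image in $(C_\bullet)_U$ is a cycle \cite[Section V.5]{Bro82}.

Let $\ell'=e_1^*/((t-1)a_1)$. Then $\ell_\phi=\ell'-\mu$ for $\phi=T_\mu$. Subtracting from each
argument of $D$ the preceding one, we find
\[
\omega(\zeta)=(-1)^{m-1}(m-1)!\;D(\ell',\mu_1,\dots,\mu_{m-1}).
\]
Moreover, $D(e_1^*,\mu_1,\dots,\mu_{m-1})=\pm\,t^{-1}a_1a_m^{m-2}(t-1)$. Hence
\[
\omega(\zeta)=\pm(m-1)!\;t^{-1}a_m^{m-2},
\]
which has valuation $-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThMet}]
Suppose that $H$ is of type $\FP_{n-2}$, and recall that $n-2=m-1$. Let $Y_\bullet$ be a free
$\Z[H]$-resolution of $\Z$ with $Y_{m-1}$ finitely generated. Any two free resolutions are chain
homotopy equivalent \cite[Section I.7]{Bro82}. So there are a $\Z[H]$-chain map
$\alpha\colon C_\bullet\to C_\bullet$ which factors through $Y_\bullet$, and a $\Z[H]$-linear
homotopy $\eta$ with
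\[
1-\alpha=\delta\eta+\eta\delta .
\]
The image $\alpha(C_{m-1})$ lies in a finitely generated submodule of $C_{m-1}$. Hence there is a
finite set $\Sigma\subset H$ such that $\alpha(C_{m-1})$ is contained in the additive span of the
tuples $(\phi s_1,\dots,\phi s_m)$, with $\phi\in H$ and $s_j\in\Sigma$.

Apply Proposition \ref{PropCocycle} to $\Sigma$. We have $\omega(\delta\eta\zeta)=0$ by $(i)$. The
map $\omega\circ\eta$ is $U$-invariant on $C_{m-2}$, and $\delta\zeta$ vanishes in $(C_{m-2})_U$. So
$\omega(\eta\delta\zeta)=0$ as well. Therefore $\omega(\zeta)=\omega(\alpha\zeta)$. The right-hand
side has non-negative valuation by $(ii)$, whereas the left-hand side has valuation $-1$ by
$(iii)$. This is a contradiction.
\end{proof}

\section{Free soluble, polynilpotent and metabelian groups}\label{SecCor}

We now derive the corollaries stated in the introduction.

\begin{proof}[Proof of Corollary \ref{CorSol}]
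If $n=1$ or $d=1$, then $\Aut(S_{n,d})=\GL_n(\Z)$. If $n=2$, or if $d=2$ and $n\ge4$, every
automorphism is tame \cite{Bac65,BFM76,BM85}. In all these cases the group is finitely generated.

For $d=2$ and $n=3$, it is not finitely generated, by \cite{BM82} or by Theorem \ref{ThMet}. For
$n,d\ge3$, we apply Theorem \ref{ThGen}$(i)$ with $N=F^{(d-1)}$ and $c=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorPoly}]
Write $V=\gamma_{c_l}N$ with $N=\gamma_{c_{l-1}}(\cdots\gamma_{c_1}F\cdots)$. Then $N$ is a
non-trivial fully invariant subgroup of $F$ contained in $F'$. If $l\ge3$, we have $N\le F''$ and
Theorem \ref{ThGen}$(i)$ applies. If $l=2$ and $c_2\ge3$, Theorem \ref{ThGen}$(ii)$ applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorNielsen}]
Take $N=F^{(d-1)}$ and $c=2$, and let $r$ be as in Section \ref{SecTraces}. The vectors in question
correspond to the automorphisms $\phi_k$ defined by \eqref{EqPhi}, where we now also allow $k=0$.
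The automorphism $\phi_0$ is tame. For $k\ge1$, formula \eqref{EqValue} with
$\beta=-(x_1+\dots+x_1^k)$ shows that $\phi_k\in\Gamma_k$, and we have proved that
$\phi_k\notin\Gamma_{k-1}$.

Suppose that the vectors with indices $j<k$ are Nielsen equivalent. Then $\phi_k=\phi_j\psi$ with
$\psi$ tame. By Proposition \ref{PropChain}, this gives $\phi_k\in\Gamma_j\subset\Gamma_{k-1}$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorM4}]
By Theorem \ref{ThMet}, the group $\Aut(M_4)$ is not of type $\FP_2$, so it is not finitely
presented. For $n=4$, the map $\Aut(F)\to\Aut(M_4)$ is onto \cite{BM85}, and $\Aut(F)$ is finitely
presented \cite[Section 3.5]{MKS66}. Hence its kernel is not the normal closure of a finite set.
\end{proof}

\end{document}
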